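\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newcommand*{\N}{\mathbb{N}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\PP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Counter-Based Construction of Scalar Sequences\\ of Sublogarithmic Erd\H{o}s Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The discrepancy of a sequence $f$ up to $N$ is the largest modulus of a sum
$f(d)+f(2d)+\dots+f(kd)$ with $kd\le N$. Tao proved that it is unbounded
whenever $|f(n)|\ge1$ for all $n$. Erd\H{o}s suggested that for $\pm1$ sequences
it grows at least like $\log N$, which is the growth of the best known examples,
and Tao left open whether any scalar sequence does significantly better.
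We construct two sequences of discrepancy
$O((\log N)^{15/16}(\log\log N)^{3/2})$. The first consists of roots of unity.
The second is real and satisfies $1\le|f(n)|\le1+\exp(-c(\log n)^{1/16})$.
Thus the logarithmic lower bound is false for complex numbers of modulus one,
and it is false for real numbers whose moduli tend to one. The proofs are
unconditional. The case of values exactly $\pm1$ remains open.
\end{abstract}

\section{Introduction}

A central task of discrepancy theory is to assign signs to the points of a set
so that every member of a given family of subsets has a small sum. For the
family of all arithmetic progressions in $\{1,\dots,N\}$ the best achievable
bound has order $N^{1/4}$, by theorems of Roth~\cite{Roth} and of Matou\v{s}ek
and Spencer~\cite{MS}. Far smaller sums are possible on the \emph{homogeneous}
progressions $d,2d,\dots,kd$. For a sequence $f$ put
\[
 D_f(N)=\max_{kd\le N}\,|f(d)+f(2d)+\dots+f(kd)|.
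\]
Erd\H{o}s~\cite{Erdos} conjectured that $D_f$ is unbounded for every $\pm1$
sequence. He also suggested the stronger statement
\begin{equation}\label{eq:conj}
 D_f(N)\ge c\log N\quad\text{for some }c>0;
\end{equation}
see also~\cite{EG}, and~\cite{BCH} for the multiplicative case. A modified
Dirichlet character studied by Borwein, Choi and Coons~\cite{BCC} has
discrepancy of order $\log N$, so (\ref{eq:conj}) would be sharp.

Konev and Lisitsa~\cite{KL} showed with SAT solvers that discrepancy $2$ can be
maintained for $1160$ terms and no longer. They also found that the longest
completely multiplicative sequence of discrepancy $3$ has $127\,645$ terms, a
value obtained by Le~Bras, Gomes and Selman~\cite{LGS} as well.
Tao~\cite{Tao} then proved that $D_f$ is always unbounded, and
McNamara~\cite{McN} gave a quantitative version with an iterated logarithm as
the lower bound. Tao's theorem covers complex numbers of modulus one, a variant
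that had been singled out in~\cite{Gowers}. It covers, more generally, all
sequences of vectors of norm at least one in a Hilbert space
\cite[Theorem~1.1 and Section~2]{Tao}.

The rate of growth has remained unknown. With infinitely many dimensions
available, unit vectors can have discrepancy $O(\sqrt{\log N})$
\cite[Example~1.5]{Tao}. The saving comes from orthogonality, and it is lost
when the orthogonal vectors are replaced by random signs. Having observed this,
Tao left open whether there are scalar sequences whose discrepancy grows
significantly more slowly than $\log N$ \cite[Example~1.6]{Tao}. To our
knowledge, no real or complex sequence with $|f(n)|\ge1$ and $D_f(N)=o(\log N)$
has been given.

We show that such sequences exist, and that one can save a power of the
logarithm:
\[
 D_f(N)=O\bigl((\log N)^{15/16}(\log\log N)^{3/2}\bigr).
\]
The terms can be taken to be roots of unity. Alternatively, they can be taken to
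be real numbers whose distance from $\pm1$ decays faster than any power of
$1/\log n$. This answers the question on scalar sequences, with growth measured
on initial segments as in (\ref{eq:conj}), and it refutes (\ref{eq:conj}) for
complex numbers of modulus one. We do not decide (\ref{eq:conj}) for values
exactly $\pm1$. Nor do we treat the variant in which only the number $k$ of
terms is bounded and $d$ is unrestricted.

Our construction has a loose parallel in~\cite{KL}. There the discrepancy condition is broken
into constraints on the cells of a sequential counter~\cite{Sinz}, and
arithmetic structure is imposed so that few variables remain free. We use
a counter that records divisibility instead of partial sums. The free
variables form a finite table of signs, and we prove that the resulting
constraints are satisfiable by a probabilistic argument instead of a solver.
The new step is to blend the outputs of adjacent cells of the counter. Each
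constraint then becomes an average over many dilations, and the large sieve
shows that this average has a small variance.

The unblended construction generalises the example of~\cite{BCC}. Our use of
Chebyshev polynomials to approximate a conjunction follows Linial and
Nisan~\cite{LN} and Nisan and Szegedy~\cite{NS}.

Section~\ref{sec:prelim} fixes the notation and describes the counter.
Section~\ref{sec:encoding} reduces the discrepancy bound to two families of
constraints. The main theorems are proved in Section~\ref{sec:results} and
discussed in Section~\ref{sec:conclusions}. The proofs that the constraints can
be met are in Appendix~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We first fix the notation for sequences, then list the standard estimates that
we use, and finally define the counter.

We write $X\ll Y$ for $|X|\le CY$ with an absolute constant $C$. We put
$e(x)=\exp(2\pi\sqrt{-1}\,x)$, and $\|x\|$ is the distance from $x$ to the
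nearest integer. The exponent of a prime $p$ in $n$ is $v_p(n)$. The product of
the elements of a finite set $G$ is $\Pi(G)$, with $\Pi(\emptyset)=1$. A
statement in square brackets stands for $1$ if it is true and for $0$ otherwise.
Throughout, $Q$ is a sufficiently large integer and $\PP$ is the set of primes
in $(Q,2Q]$.

\subsection{Discrepancy of Sequences}

A sequence is a function $f:\N\to\mathbb{C}$, where $\N=\{1,2,\dots\}$. For
$d\in\N$ and real $y\ge0$ let
\[
 S(f;d,y)=\sum_{n\le y,\ d\mid n}f(n).
\]
Thus $D_f(N)$ is the maximum of $|S(f;d,y)|$ over all $d$ and all $y\le N$.

\begin{example}[\cite{BCC}]\label{ex:bcc}
Let $u(n)$ be $0,1,-1$ for $n\equiv0,1,2\pmod 3$, respectively. All sums
$S(u;d,y)$ have modulus at most $1$, but $u$ vanishes on the multiples of $3$.
The gaps are filled by putting $f(n)=u(n/3^{v_3(n)})$. Every power of $3$ up to
$N$ now contributes one partial sum of $u$. Hence $S(f;1,N)$ is the number of
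ternary digits of $N$ equal to $1$, and $D_f(N)$ has order $\log N$.
\end{example}

We shall replace $3$ by a large modulus $M$, and $u$ by a sequence that vanishes
only on the multiples of $M$ and has sums much smaller than $\log M$.

\subsection{Standard Estimates}

By the prime number theorem, $|\PP|\sim Q/\log Q$ and $\log\Pi(\PP)\sim Q$.
We need three more facts.

\emph{Hoeffding's inequality}~\cite{Hoeffding}. For independent uniform signs
$\epsilon_j$ and real numbers $a_j$, the probability that
$|\sum a_j\epsilon_j|\ge\Lambda$ is at most
$2\exp(-\Lambda^2/(2\sum a_j^2))$. A sum of $s$ independent $0/1$ variables
falls below its mean by $\kappa s$ or more with probability at most
$\exp(-2\kappa^2s)$.

\emph{The Erd\H{o}s--Tur\'an inequality} \cite[Chapter~2, Theorem~2.5]{KN}.
Let $X$ be uniformly distributed on a finite multiset of reals, and let
$H\in\N$. The probability that the fractional part $\{X\}$ lies in a given
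subinterval of $[0,1)$ differs from the length of that interval by
$O(1/H+\sum_{r\le H}|\E e(rX)|/r)$. For $\psi(x)=\{x\}-\frac12$ we have
$\E\psi(X)=\int_0^1(\Pr(\{X\}>t)-(1-t))\,dt$, and so
\begin{equation}\label{eq:ET}
 |\E\psi(X)|\ll\frac1H+\sum_{r=1}^H\frac{|\E e(rX)|}{r}.
\end{equation}

\emph{The large sieve}~\cite{Montgomery}. If $\|\beta_j-\beta_{j'}\|\ge\delta$
for all $j\ne j'$, then for all complex $a_1,\dots,a_Y$,
\begin{equation}\label{eq:LS}
 \sum_j\Bigl|\sum_{v=1}^Ya_ve(v\beta_j)\Bigr|^2
 \le(Y+\delta^{-1})\sum_{v=1}^Y|a_v|^2.
\end{equation}

\subsection{A Sequential Counter for Divisibility}

A \emph{schedule} is a list $G_1,\dots,G_I$ of subsets of $\PP$, called
\emph{blocks}, in which consecutive blocks are disjoint. We add
$G_0=G_{I+1}=\emptyset$ and put
\[
 M_0=1,\qquad M_{i+1}=M_i\,\Pi(G_i)\quad(0\le i\le I),\qquad M=M_{I+1}.
\]
For $n\in\N$ and $0\le i\le I+1$ define
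\[
 \sigma_i(n)=[M_i\mid n],\qquad
 Z_i(n)=\{p\in G_i: v_p(n)\le v_p(M_i)\}.
\]
The bits $\sigma_i(n)$ form a unary counter: $\sigma_0(n)=\sigma_1(n)=1$ and
\[
 \sigma_{i+1}(n)=\sigma_i(n)\cdot[Z_i(n)=\emptyset].
\]
If $M\nmid n$, the counter \emph{stops} at the largest index $i=i(n)$ with
$\sigma_i(n)=1$. Then $1\le i\le I$, the set $Z_i(n)$ is not empty, and
$Z_j(n)$ is empty for every $j<i$.

Two adjacent cells behave simply along a homogeneous progression.

\begin{proposition}\label{prop:counter}
Let $0\le i\le I$ and $d\in\N$, and let $d_1=\operatorname{lcm}(d,M_i)$. Then
for $j\in\{i,i+1\}$ and all $k\in\N$ we have
$Z_j(d_1k)=\{p\in Z_j(d):p\nmid k\}$.
\end{proposition}
\begin{proof}
Let $p\in G_j$. Since $G_i$ and $G_{i+1}$ are disjoint, $v_p(M_j)=v_p(M_i)$.
Hence $v_p(d_1)=v_p(M_j)$ if $p\in Z_j(d)$, and $v_p(d_1)>v_p(M_j)$ otherwise.
\end{proof}

\section{Counter Encoding of the Discrepancy Problem}\label{sec:encoding}

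A \emph{sign table} assigns to each $q\in\PP$ an odd $q$-periodic function
$u_q:\mathbb{Z}\to\{-1,0,1\}$ that vanishes exactly on the multiples of $q$. It
is determined by the signs $u_q(1),\dots,u_q((q-1)/2)$. Each $u_q$ sums to zero
over a period. Fix a sign table and a schedule. The \emph{output} of cell $i$ is
\[
 \omega_i(n)=u_q\bigl(n/q^{v_q(n)}\bigr),\qquad q=\min Z_i(n),
\]
and $\omega_i(n)=0$ if $Z_i(n)$ is empty.

The direct analogue of Example~\ref{ex:bcc} is the sequence $\omega_{i(n)}(n)$.
Its sums receive a separate contribution from every prime of every block. We
mix it with the output of the next cell. The mixing uses a \emph{gate} $\gamma$,
which is a real function on the non-negative integers with $\gamma(0)=1$, and
functions $g_i$ such that
\begin{equation}\label{eq:g}
 g_i(0)=0,\qquad g_{i-1}(1-x)=1-g_i(x).
\end{equation}
Put $\alpha_i(n)=\gamma(|Z_i(n)|)$. Let $F(n)=0$ if $M\mid n$. Otherwise let
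$i=i(n)$ and, omitting the argument $n$ on the right,
\begin{equation}\label{eq:F}
 F(n)=(1-g_i(\Theta))\,\omega_i+g_i(\Theta)\,\omega_{i+1},
 \qquad \Theta=\alpha_i(1-\alpha_{i+1}).
\end{equation}
We use two choices, both of which satisfy (\ref{eq:g}). The \emph{unimodular
rule} is
\[
 \gamma(z)=2^{-z},\qquad g_i(x)=\tfrac12\bigl(1-e((-1)^ix/2)\bigr).
\]
The \emph{real rule} has $g_i(x)=x$ and the following gate.

\begin{proposition}\label{prop:gate}
There is a finite sum $\gamma(z)=\sum_r\lambda_r\theta_r^z$, with
$Q^{-1/5}\le\theta_r\le\frac12$, real $\lambda_r$ and $\sum_r|\lambda_r|\ll1$,
such that $\gamma(0)=1$ and $|\gamma(z)|\ll2^{-Q^{1/10}}$ for all integers
$z\ge1$.
\end{proposition}
\begin{proof}
Put $\eta=Q^{-1/5}$ and $R=\lceil Q^{1/10}\rceil$. Let $C$ be the Chebyshev
polynomial of degree $R$, transferred affinely from $[-1,1]$ to
$[\eta,\frac12]$. It takes the values $\pm1$ alternately at points
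$\theta_0<\dots<\theta_R$ of this interval. Let
$\lambda_r=\prod_{j\ne r}\theta_j/(\theta_j-\theta_r)$. By Lagrange
interpolation, $\sum_r\lambda_rU(\theta_r)=U(0)$ for every polynomial $U$ of
degree at most $R$. Thus $\gamma(0)=1$ and $\gamma(1)=\dots=\gamma(R)=0$.

The $\lambda_r$ alternate in sign. So, with $x=(1+2\eta)/(1-2\eta)$,
\[
 \sum_r|\lambda_r|=|C(0)|\le\bigl(x+\sqrt{x^2-1}\bigr)^R
 \le\exp(O(R\sqrt\eta))\ll1.
\]
For $z>R$ it follows that $|\gamma(z)|\ll2^{-z}\le2^{-Q^{1/10}}$.
\end{proof}

\begin{proposition}\label{prop:values}
Let $M\nmid n$. Under the unimodular rule $F(n)$ is a $2^Q$-th root of unity.
Under the real rule $F(n)$ is real and $|F(n)|=1+O(2^{-Q^{1/10}})$.
\end{proposition}
\begin{proof}
Let $i=i(n)$, so that $\omega_i=\pm1$. If $Z_{i+1}(n)$ is empty, then $\Theta=0$
and $F(n)=\omega_i$. If not, $\omega_{i+1}=\pm\omega_i$, and $F(n)$ equals
$\omega_i$ or $(1-2g_i(\Theta))\,\omega_i$. Under the unimodular rule
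$1-2g_i(\Theta)=e(\pm\Theta/2)$, and $2^{|\PP|}\Theta$ is an integer because
$G_i$ and $G_{i+1}$ are disjoint. Under the real rule
$|\Theta|\ll2^{-Q^{1/10}}$, because $Z_i(n)$ is not empty.
\end{proof}

\begin{example}
The unimodular rule makes sense for any odd primes. Take the schedule
$\{3\},\{5\},\{3\},\{5\}$ with $u_3(1)=u_5(1)=u_5(2)=1$, and let $\zeta=e(1/8)$.
For $n=2$ the counter stops at cell $1$. We have $\Theta=\frac14$,
$\omega_1=-1$ and $\omega_2=1$, so $F(2)=-\zeta^{-1}$. For $n=5$ the set $Z_2(5)$
is empty, so $F(5)=u_3(5)=-1$. The first six terms are
\[
 (1,\ -\zeta^{-1},\ -\zeta,\ \zeta^{-1},\ -1,\ \zeta).
\]
\end{example}

We now describe the sums that control the discrepancy of $F$. Let
$A=\{q_1<q_2<\dots\}$ and $B$ be disjoint subsets of $\PP$. Let
$m=(m_1,m_2,\dots)$ be integers with $q_j\nmid m_j$, and let
$0<\theta\le\frac12$. Put
\[
 \omega_{A,m}(k)=\sum_{j=1}^{|A|}[q_1\cdots q_{j-1}\mid k]\,u_{q_j}(m_jk),
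 \qquad z_B(k)=|\{p\in B:p\nmid k\}|.
\]
Only the least $q_j$ that does not divide $k$ contributes to $\omega_{A,m}(k)$.
The \emph{test sums} and their normalised supremum are
\[
 T(A,B,m,\theta,y)=\sum_{k\le y}\theta^{z_B(k)}\omega_{A,m}(k),\qquad
 T^*(A,B)=\sup_{m,\theta,y}\frac{|T(A,B,m,\theta,y)|}{1+Q^{-2/5}\theta^{-2}}.
\]

\begin{theorem}\label{th:encoding}
Under either rule, for all $d$ and $y$,
\[
 |S(F;d,y)|\ll\sum_{i=1}^I\ \sum_{i'=i\pm1}\
 \max_{A\subseteq Z_i(d)}T^*(A,Z_{i'}(d)).
\]
\end{theorem}
\begin{proof}
Define
\[
 E_i^-(a,b)=g_{i-1}(b(1-a)),\qquad E_i^+(a,b)=g_i(a)-g_i(a(1-b)).
\]
We claim that
\begin{equation}\label{eq:decomp}
 F=\sum_{i=1}^I\omega_i\bigl(\sigma_{i-1}E_i^-(\alpha_i,\alpha_{i-1})
 +\sigma_iE_i^+(\alpha_i,\alpha_{i+1})\bigr).
\end{equation}
If $M\mid n$, all $\omega_i(n)$ vanish. Suppose that $M\nmid n$. For $i<i(n)$ we
have $\omega_i=0$, and for $i>i(n)+1$ we have $\sigma_{i-1}=\sigma_i=0$. For
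$i=i(n)+1$ the coefficient of $\omega_i$ is $g_{i-1}(\Theta)$. For $i=i(n)$ we
have $\alpha_{i-1}=1$, so by (\ref{eq:g}) the coefficient is
\[
 g_{i-1}(1-\alpha_i)+g_i(\alpha_i)-g_i(\Theta)=1-g_i(\Theta).
\]
These coefficients agree with (\ref{eq:F}). If $i(n)=I$, the term
$\omega_{I+1}$ is zero. This proves (\ref{eq:decomp}).

Next, each $E=E_i^\pm$ has an expansion, valid for all integers $z,z'\ge0$,
\begin{equation}\label{eq:expansion}
 E(\gamma(z),\gamma(z'))=\sum_r\mu_r\tau_r^z\theta_r^{z'},\qquad
 \sum_r|\mu_r|(1+Q^{-2/5}\theta_r^{-2})\ll1,
\end{equation}
with $0<\tau_r\le1$ and $0<\theta_r\le\frac12$. Under the real rule $E(a,b)$ is
$b(1-a)$ or $ab$, and Proposition~\ref{prop:gate} gives (\ref{eq:expansion}).
Under the unimodular rule $E$ is one of four fixed entire functions, and
$E(a,0)=0$. Its Taylor series therefore contains only positive powers of $b$.
It converges absolutely at $(a,b)=(1,4)$, which again gives
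(\ref{eq:expansion}).

It remains to consider, for $i'=i\pm1$ and $i_0=\min(i,i')$, the sum
\begin{equation}\label{eq:piece}
 \sum_{n\le y,\ d\mid n}\sigma_{i_0}(n)\,\omega_i(n)\,
 \tau^{|Z_i(n)|}\theta^{|Z_{i'}(n)|}.
\end{equation}
Only the numbers $n=d_1k$ with $d_1=\operatorname{lcm}(d,M_{i_0})$ contribute.
Let $U$ be a random subset of $Z_i(d)$ that contains each element independently
with probability $1-\tau$. By Proposition~\ref{prop:counter},
\[
 \tau^{|Z_i(d_1k)|}=\Pr(\Pi(U)\mid k).
\]
So (\ref{eq:piece}) is the expectation of the sum of
$\omega_i(n)\theta^{|Z_{i'}(n)|}$ over the multiples $n\le y$ of
$d_2=d_1\Pi(U)$.

Put $A=Z_i(d)\setminus U=\{q_1<q_2<\dots\}$, $B=Z_{i'}(d)$ and
$m_j=d_2/q_j^{v_{q_j}(d_2)}$. The set $B$ is disjoint from $A$ and from $U$. By
Proposition~\ref{prop:counter} again, $\omega_i(d_2k)=\omega_{A,m}(k)$ and
$|Z_{i'}(d_2k)|=z_B(k)$. Thus (\ref{eq:piece}) is an average of the test sums
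$T(A,B,m,\theta,y/d_2)$. Now apply (\ref{eq:expansion}) and (\ref{eq:decomp}).
\end{proof}

\subsection{Satisfiability of the Constraints}

Theorem~\ref{th:encoding} separates the choice of the signs from the choice of
the schedule. The next two propositions make these choices. Both are proved in
Appendix~\ref{sec:proofs}.

\begin{proposition}\label{prop:table}
There is a sign table such that, for all disjoint $A,B\subseteq\PP$,
\begin{enumerate}
\item[(i)] $T^*(A,B)\ll|A|\sqrt{Q\log Q}$;
\item[(ii)] $T^*(A,B)\ll Q^{9/10}(\log Q)^{3/2}$ if $|A|\le16|B|$.
\end{enumerate}
\end{proposition}

Part (ii) is the source of the saving. A block with a positive proportion of the
primes in $\PP$ adds about $Q$ to $\log M$, but it costs only $Q^{9/10+o(1)}$.
The saving needs enough primes in the neighbouring cells, and an unfavourable
$d$ may remove them. Call $i$ \emph{regular for $d$} if
\[
 |Z_i(d)|\le16|Z_{i-1}(d)|\quad\text{and}\quad|Z_i(d)|\le16|Z_{i+1}(d)|.
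\]

\begin{proposition}\label{prop:schedule}
Let $J=\lceil Q^{3/5}\rceil$. There is a schedule with $I=3J$ and
$M=\Pi(\PP)^J$ such that, for every $d$, the sum of $|Z_i(d)|$ over the indices
$1\le i\le I$ that are not regular for $d$ is $O(Q)$.
\end{proposition}

\section{Results}\label{sec:results}

We begin with the replacement for the function $u$ of Example~\ref{ex:bcc}.

\begin{theorem}\label{th:block}
For every sufficiently large integer $Q$ there are an integer $M$, with
$\log M\sim Q^{8/5}$ as $Q\to\infty$, and two sequences $F$ that vanish on the
multiples of $M$ and satisfy
\[
 |S(F;d,y)|\ll Q^{3/2}(\log Q)^{3/2}\quad\text{for all $d$ and $y$}.
\]
For $M\nmid n$, the terms of the first are $2^Q$-th roots of unity, and the
terms of the second are real with $1\le|F(n)|\le1+O(2^{-Q^{1/10}})$.
\end{theorem}
\begin{proof}
Take the table of Proposition~\ref{prop:table} and the schedule of
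Proposition~\ref{prop:schedule}. Then $\log M=J\log\Pi(\PP)\sim Q^{8/5}$. In
Theorem~\ref{th:encoding}, use Proposition~\ref{prop:table}(ii) for the regular
indices and Proposition~\ref{prop:table}(i) for the others. Under either rule,
\[
 |S(F;d,y)|\ll J\,Q^{9/10}(\log Q)^{3/2}+Q\sqrt{Q\log Q}
 \ll Q^{3/2}(\log Q)^{3/2}.
\]
The values are given by Proposition~\ref{prop:values}. In the real case we
multiply $F$ by a constant $1+O(2^{-Q^{1/10}})$ to make its non-zero terms at
least $1$ in modulus.
\end{proof}

Joining these sequences end to end gives the main result.

\begin{theorem}\label{th:main}
There are an absolute constant $c>0$ and two sequences $f$ with
\[
 D_f(N)\ll(\log N)^{15/16}(\log\log N)^{3/2}\quad\text{for all }N\ge16.
\]
Every term of the first is a root of unity. The second is real and satisfies
\[
 1\le|f(n)|\le1+\exp\bigl(-c(\log n)^{1/16}\bigr)\quad\text{for all }n.
\]
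\end{theorem}
\begin{proof}
Fix a large $Q_0$ and let $Q_t=2^tQ_0$. Let $N_t$ and $F_t$ be the modulus and
the sequence of the required kind given by Theorem~\ref{th:block} for $Q=Q_t$.
Since $Q_0$ is large, the $N_t$ increase and
$\frac12Q_t^{8/5}\le\log N_t\le2Q_t^{8/5}$. Put $N_{-1}=1$ and
\[
 f(n)=F_t(n)\quad\text{for }N_{t-1}\le n<N_t.
\]
No such $n$ is a multiple of $N_t$. In the first case $f(n)$ is therefore a root
of unity. In the second, $0\le|f(n)|-1\le2^{-Q_t^{1/10}/2}$ and
$Q_t^{1/10}\ge(\frac12\log n)^{1/16}$, which gives the stated bound.

Let $N_{t-1}\le N<N_t$ and $y\le N$. The part of $S(f;d,y)$ that comes from
$[N_{r-1},N_r)$ is a difference of two sums $S(F_r;d,\cdot)$. Hence
\[
 D_f(N)\ll\sum_{r=0}^tQ_r^{3/2}(\log Q_r)^{3/2}\ll Q_t^{3/2}(\log Q_t)^{3/2}.
\]
Finally, $Q_t\ll(\log N)^{5/8}$. This follows from $N\ge N_{t-1}$ if $t\ge1$,
and it is trivial if $t=0$.
\end{proof}

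The sequences of Theorem~\ref{th:main} take infinitely many values. With
finitely many values, the constant in front of $\log N$ can be made as small as
we please.

\begin{theorem}\label{th:finite}
For every $\varepsilon>0$ there are an integer $K$ and a sequence $f$ of $K$-th
roots of unity such that $D_f(N)\le\varepsilon\log N$ for all large $N$.
\end{theorem}
\begin{proof}
Take $M$ and the first sequence $F$ of Theorem~\ref{th:block}, and let $K=2^Q$.
As in Example~\ref{ex:bcc}, put
\[
 f(n)=\sum_{v\ge0}[M^v\mid n]\,F(n/M^v).
\]
Exactly one summand is non-zero. The contribution of $v$ to $S(f;d,y)$ is
$S(F;d/\gcd(d,M^v),y/M^v)$, and it vanishes if $M^v>y$. Therefore
\[
 \limsup_{N\to\infty}\frac{D_f(N)}{\log N}
 \ll\frac{Q^{3/2}(\log Q)^{3/2}}{\log M}\ll Q^{-1/10}(\log Q)^{3/2}.
\]
It remains to choose $Q$ large.
\end{proof}

Table~\ref{tab:results} compares these bounds with the earlier ones.

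\begin{table}[ht]\centering
\begin{tabular}{@{}lll@{}}
\toprule
Values & Earlier bound \cite{BCC} & This article\\
\midrule
Complex, $|f(n)|=1$ & $O(\log N)$ & $(\log N)^{15/16+o(1)}$\\
Real, $1\le|f(n)|\le1+o(1)$ & $O(\log N)$ & $(\log N)^{15/16+o(1)}$\\
$K$-th roots of unity, $K=K(\varepsilon)$ & $O(\log N)$ & $\varepsilon\log N$\\
$\pm1$ & $O(\log N)$ & no improvement\\
\bottomrule
\end{tabular}
\caption{Achievable upper bounds on $D_f(N)$\label{tab:results}}
\end{table}

\section{Conclusions}\label{sec:conclusions}

Logarithmic growth is not forced by the hypothesis under which the discrepancy
is known to be unbounded. A power of $\log N$ can be saved on the unit circle,
and even on the real line. The construction needs no orthogonality between the
terms and no unproved information about primes.

The real sequence of Theorem~\ref{th:main} is very close to a $\pm1$ sequence,
but we cannot round it. The perturbation is small at each term, yet it is what
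produces the cancellation in long sums. Thus (\ref{eq:conj}) remains open for
$\pm1$ sequences. Any proof of it would have to distinguish them from real
sequences with $|f(n)|=1+O(\exp(-c(\log n)^{1/16}))$.

We have no reason to think that the exponent $15/16$ is optimal. It arises from
Lemma~\ref{lem:variance} below, and a better estimate there would lower it. We
also do not know whether a completely multiplicative sequence can achieve the
bound of Theorem~\ref{th:main}.

\appendix

\section{Proofs of Technical Results}\label{sec:proofs}

We first prove a mean square estimate. We then repeat the statements of
Propositions~\ref{prop:table} and~\ref{prop:schedule} and prove them.

\begin{lemma}\label{lem:variance}
Let $A=\{q_1<q_2<\dots\}$ and $B$ be disjoint subsets of $\PP$, with $|B|=s\ge1$
and $|A|\le16s$. Let $h$ be an integer with $2\sqrt s\le h\le3s/4$. Let $w$ be
the product of a uniformly random $h$-element subset of $B$, and put
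$\varphi(\beta)=\E e(w\beta)$. For real $x$ write $x_j=x/(q_1\cdots q_j)$. Then
\[
 V:=\sum_{j=1}^{|A|}\sum_{b=1}^{q_j-1}|\varphi(x_j+b/q_j)|^2\ll Q^{9/5}/s.
\]
\end{lemma}
\begin{proof}
Draw the factors $p_1,\dots,p_h$ of $w$ one at a time. Given its predecessors,
each is uniform on a set of at least $s/4$ primes.

\smallskip\noindent\emph{Step 1: a single index.}
Let $q\in A$. If a random integer $v$ lies in each class modulo $q$ with
probability at most $4/s$, then Parseval's identity gives, for every real
$\beta$,
\begin{equation}\label{eq:parseval}
 \sum_{b\bmod q}|\E e(v(\beta+b/q))|^2
 =q\sum_{a\bmod q}\bigl|\E\,[v\equiv a]\,e(v\beta)\bigr|^2\le\frac{8Q}{s}.
\end{equation}
The primes of $B$ are non-zero and pairwise incongruent modulo $q$. By
considering the last factor $p_h$, we see that (\ref{eq:parseval}) applies to
$w$. It also applies to $p_{h-2}p_{h-1}p_h$, conditionally on
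$p_1,\dots,p_{h-3}$.

In particular $V\ll Q$, which proves the lemma for $s\le100Q^{4/5}$. From now on
assume that $s>100Q^{4/5}$, and put
\[
 t=\lfloor\sqrt s\rfloor,\qquad \ell=\lfloor Q^{4/5}/\sqrt s\rfloor,\qquad
 \delta=\frac1{100Q^3}.
\]
Since $s\le Q$ and $Q$ is large, we have $4\le\ell\le t/50$ and $h\ge t+3$.

\smallskip\noindent\emph{Step 2: the large sieve.}
Write $w=w_0v$ with $v=p_{h-2}p_{h-1}p_h$. Let $\varphi_0(\beta)$ be the
expectation of $e(v\beta)$ given $p_1,\dots,p_{h-3}$. Multiplication by $w_0$
permutes the non-zero classes modulo $q_j$, so Jensen's inequality gives
\[
 V\le\E\sum_j\sum_{b=1}^{q_j-1}|\varphi_0(w_0x_j+b/q_j)|^2.
\]
Call $j$ \emph{crowded} if there are an index $j'$ with $j<j'\le j+\ell$, and
integers $b,b'$ with $q_j\nmid b$ and $q_{j'}\nmid b'$, such that
\begin{equation}\label{eq:crowded}
 \|w_0(x_j-x_{j'})+b/q_j-b'/q_{j'}\|<\delta.
\end{equation}
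Divide the indices into $O(s/\ell)$ intervals of at most $\ell$ consecutive
indices. In one interval, the points $w_0x_j+b/q_j$ with $j$ not crowded are
$\delta$-separated modulo one. We have $v\le8Q^3$, and each value of $v$ has
conditional probability $O(s^{-3})$. By (\ref{eq:LS}), these points contribute
$O(Q^3/s^3)$. For the crowded indices we use (\ref{eq:parseval}). If $X$ is the
number of crowded indices, we obtain
\begin{equation}\label{eq:Vsplit}
 V\ll\frac{Q^3}{s^2\ell}+\frac Qs\,\E X.
\end{equation}
The first term is $O(Q^{11/5}s^{-3/2})=O(Q^{9/5}/s)$. It is therefore enough to
show that $\E X\ll\ell\sqrt s$, since $\ell\sqrt s\le Q^{4/5}$.

\smallskip\noindent\emph{Step 3: removing random factors.}
Put $\epsilon=4Q^2\delta=1/(25Q)$. Call $p\in\PP$ \emph{exceptional} for a real
number $\xi$ if $|p\xi-a|\le\epsilon$ for some integer $a$ with $p\nmid a$. At
most one prime is exceptional for a given $\xi$. Indeed, two such primes $p,p'$
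would give
\[
 \frac1{pp'}\le\Bigl|\frac ap-\frac{a'}{p'}\Bigr|
 \le\frac\epsilon p+\frac\epsilon{p'},
\]
whereas $\epsilon(p+p')<1$.

Write $w_0=w_1w_2$, where $w_2$ is the product of the last $t$ factors of $w_0$.
Condition on the factors of $w_1$ and put $X_j=w_1x_j$. For a pair of indices
$j<j'\le j+\ell$ let
\[
 \xi=q_jq_{j'}(X_j-X_{j'}).
\]
Multiply $\xi$ by the factors of $w_2$ in the order in which they are drawn.
Call the pair \emph{bad} if one of these factors is exceptional for the number
that it multiplies. A pair is bad with probability at most $4t/s$. There are at
most $16s\ell$ pairs, so the expected number of bad pairs is $O(\ell t)$.

Suppose that a pair satisfies (\ref{eq:crowded}) and is not bad. Multiplying
(\ref{eq:crowded}) by $q_jq_{j'}$, we find an integer
$a'\equiv-bq_{j'}\pmod{q_j}$ with $|w_2\xi-a'|\le\epsilon$. The last factor of
$w_2$ is not exceptional, so it divides $a'$. Dividing by it decreases the
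error, and we can repeat the argument for all $t$ factors. Thus $a'=w_2a$, where
\[
 |\xi-a|\le\epsilon/w_2<Q^{-t},\qquad q_j\nmid a.
\]
Now $X_j=DX_{j'}$ with $D=q_{j+1}\cdots q_{j'}$, and so
$\xi=q_jq_{j'}(D-1)X_{j'}$. Hence $X_{j'}$ is within $Q^{-t}$ of the rational
number $\rho=a/(q_jq_{j'}(D-1))$. In lowest terms, the denominator of $\rho$ is
divisible by $q_j$ and is at most $(2Q)^{\ell+2}\le Q^{3\ell}$.

Call $j$ \emph{marked} if there are an index $j'\in(j,j+\ell]$ and a rational
$\rho$ such that $|X_{j'}-\rho|<Q^{-t}$ and the denominator of $\rho$ is a
multiple of $q_j$ not exceeding $Q^{3\ell}$. We call $(j',\rho)$ a
\emph{witness} for $j$. We have shown that every crowded index is marked or is
the first member of a bad pair.

\smallskip\noindent\emph{Step 4: counting marked indices.}
Consider an interval of at most $t/4$ consecutive indices, and choose a witness
for each marked index in it. Let $(j^*,\rho^*)$ be a chosen witness with the
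largest first entry. For any chosen witness $(j',\rho)$ we have
$X_{j'}=D'X_{j^*}$, with a positive integer
$D'\le(2Q)^{t/4+\ell}\le Q^{t/2+2\ell}$. Since $t\ge50\ell$,
\[
 |\rho-D'\rho^*|\le(1+D')Q^{-t}\le2Q^{2\ell-t/2}<Q^{-6\ell}.
\]
Both $\rho$ and $D'\rho^*$ have denominator at most $Q^{3\ell}$, so they are
equal. Consequently the denominator of $\rho$ divides that of $\rho^*$. The
latter is thus divisible by $q_j$ for every marked $j$ in the interval. As
$q_j>Q$, there are fewer than $3\ell$ such $j$.

We can cover all indices by $O(s/t)$ intervals of this kind. Hence
$\E X\ll\ell s/t+\ell t\ll\ell\sqrt s$, as required in (\ref{eq:Vsplit}).
\end{proof}

\medskip\noindent\textsc{Proposition~\ref{prop:table}.}
{\it There is a sign table such that, for all disjoint $A,B\subseteq\PP$,
\begin{enumerate}
\item[(i)] $T^*(A,B)\ll|A|\sqrt{Q\log Q}$;
\item[(ii)] $T^*(A,B)\ll Q^{9/10}(\log Q)^{3/2}$ if $|A|\le16|B|$.
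\end{enumerate}}

\begin{proof}
Choose the signs $u_q(1),\dots,u_q((q-1)/2)$, for $q\in\PP$, independently and
uniformly. We show that both parts hold with probability $1-o(1)$ as
$Q\to\infty$.

\smallskip\noindent(i)
A sum $\sum_{k\le y}u_q(ak)$ with $q\nmid a$ depends only on $a$ and
$\lfloor y\rfloor$ modulo $q$. It is a linear form in at most $Q$ independent
signs, with coefficients in $\{-1,0,1\}$. There are at most $4Q^3$ such sums.
By Hoeffding's inequality, with probability $1-o(1)$ all of them satisfy
\begin{equation}\label{eq:single}
 \Bigl|\sum_{k\le y}u_q(ak)\Bigr|\le4\sqrt{Q\log Q}.
\end{equation}

Let $s=|B|$. If a random set $W\subseteq B$ contains each element independently
with probability $\theta$, then $\theta^{z_B(k)}=\Pr(\Pi(B\setminus W)\mid k)$.
Conditioning on $|W|$ gives
\begin{equation}\label{eq:mixture}
 T(A,B,m,\theta,y)=\sum_{h=0}^s\binom sh\theta^h(1-\theta)^{s-h}\,T_h,
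\end{equation}
where, with $W$ now a uniformly random $h$-element subset of $B$,
\[
 T_h=\sum_{k\le y}\Pr(\Pi(B\setminus W)\mid k)\,\omega_{A,m}(k).
\]
Put $w=\Pi(W)$, $x=y/\Pi(B)$ and $x_j=x/(q_1\cdots q_j)$. Substituting
$k=q_1\cdots q_{j-1}\Pi(B\setminus W)\,k'$ in the $j$-th term of
$\omega_{A,m}$, we get
\begin{equation}\label{eq:Th}
 T_h=\E\sum_{j=1}^{|A|}\ \sum_{k'\le q_jx_jw}
 u_{q_j}\bigl(m_jq_1\cdots q_{j-1}\Pi(B\setminus W)\,k'\bigr).
\end{equation}
So (\ref{eq:single}) implies, for every $h$,
\begin{equation}\label{eq:trivial}
 |T_h|\le4|A|\sqrt{Q\log Q}.
\end{equation}
Together with (\ref{eq:mixture}), this proves (i).

\smallskip\noindent(ii)
We may assume that $s\ge1$, since otherwise $A$ is empty. Call $h$
\emph{typical} if $2\sqrt s\le h\le3s/4$. Fix $A,B,m,y$ with $|A|\le16s$, and
fix a typical $h$.

In (\ref{eq:Th}), group the numbers $k'$ into the classes
$k'\equiv-bw\pmod{q_j}$ with $1\le b<q_j$. The multiples of $q_j$ contribute
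nothing. On the class of $b$ the summand is $-u_{q_j}(m_j'b)$, where
$m_j'=m_jq_1\cdots q_{j-1}\Pi(B)$ does not depend on $W$. The number of terms in
this class is
\[
 \lfloor w(x_j+b/q_j)\rfloor-\lfloor wb/q_j\rfloor
 =wx_j-\psi(w(x_j+b/q_j))+\psi(wb/q_j).
\]
The part $wx_j$ cancels in the sum over $b$. Writing
$\Psi(\beta)=\E\psi(w\beta)$, we obtain
\begin{equation}\label{eq:linear}
 T_h=\sum_{j=1}^{|A|}\sum_{b=1}^{q_j-1}u_{q_j}(m_j'b)
 \bigl(\Psi(x_j+b/q_j)-\Psi(b/q_j)\bigr).
\end{equation}

By (\ref{eq:ET}) with $H=Q$ and the Cauchy--Schwarz inequality,
\[
 |\Psi(\beta)|^2\ll Q^{-2}+\log Q\sum_{r=1}^Q\frac{|\varphi(r\beta)|^2}{r},
\]
with $\varphi$ as in Lemma~\ref{lem:variance}. Since $r\le Q<q_j$, the numbers
$rb$ run through the non-zero classes modulo $q_j$. Applying
Lemma~\ref{lem:variance} with $rx$ in place of $x$ gives
\[
 \sum_j\sum_{b=1}^{q_j-1}|\Psi(x_j+b/q_j)|^2\ll(\log Q)^2\,Q^{9/5}/s.
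\]
This holds for every real $x$, including $x=0$. Each independent sign occurs
twice in (\ref{eq:linear}). So $T_h$ is a linear form in independent signs whose
squared coefficients have sum $O((\log Q)^2Q^{9/5}/s)$. By Hoeffding's
inequality there is an absolute $c_0>0$ such that, for every $K>0$,
\begin{equation}\label{eq:tail}
 \Pr\bigl(|T_h|>KQ^{9/10}(\log Q)^{3/2}\bigr)\le2\exp(-c_0K^2s\log Q).
\end{equation}

We now count these events. The summand in the definition of $T_h$ has period
$\Pi(A)\Pi(B)$ in $k$, and by (\ref{eq:Th}) its sum over a period is zero. So we
may take $y$ to be an integer with $0\le y<\Pi(A)\Pi(B)\le(2Q)^{17s}$. Also,
$m_j$ matters only modulo $q_j$. For a given $s$ there are thus
$\exp(O(s\log Q))$ choices of $(A,B,h,m,y)$. Take $K$ to be a large absolute
constant and sum (\ref{eq:tail}) over all these choices and all $s\ge1$. With
probability $1-o(1)$, every $T_h$ with $|A|\le16s$ and $h$ typical is
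$O(Q^{9/10}(\log Q)^{3/2})$.

Finally, the total weight in (\ref{eq:mixture}) of the values of $h$ that are
not typical is at most $16/(\theta^2s)$. This is trivial if $\theta<4/\sqrt s$.
Otherwise such an $h$ is below $\theta s/2$ or above $3s/4$. As
$\theta\le\frac12$, Chebyshev's inequality bounds the weight by
$4/(\theta s)+4/s$. Using (\ref{eq:trivial}) for these $h$, we conclude that
\begin{align*}
 |T(A,B,m,\theta,y)|&\ll Q^{9/10}(\log Q)^{3/2}+\theta^{-2}\sqrt{Q\log Q}\\
 &\le(1+Q^{-2/5}\theta^{-2})\,Q^{9/10}(\log Q)^{3/2}.\qedhere
\end{align*}
\end{proof}

\medskip\noindent\textsc{Proposition~\ref{prop:schedule}.}
{\it Let $J=\lceil Q^{3/5}\rceil$. There is a schedule with $I=3J$ and
$M=\Pi(\PP)^J$ such that, for every $d$, the sum of $|Z_i(d)|$ over the indices
$1\le i\le I$ that are not regular for $d$ is $O(Q)$.}

\begin{proof}
Choose independent uniformly random subsets $L_1,\dots,L_{J+1}$ of $\PP$. For
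each \emph{level} $\nu=1,\dots,J$ put
\[
 G_{3\nu-2}=\PP\setminus L_\nu,\qquad
 G_{3\nu-1}=L_\nu\setminus L_{\nu+1},\qquad
 G_{3\nu}=L_\nu\cap L_{\nu+1}.
\]
The three blocks of a level partition $\PP$, and $G_{3\nu}$ is disjoint from
$\PP\setminus L_{\nu+1}$. So this is a schedule, and $M=\Pi(\PP)^J$. If $G_i$
belongs to level $\nu$, then $v_p(M_i)=\nu-1$ for $p\in G_i$. Hence
\[
 Z_i(d)=G_i\cap Y_\nu,\qquad\text{where }Y_\nu=\{p\in\PP:v_p(d)<\nu\}.
\]
As $d$ varies, there are at most $(J+1)^{|\PP|}=\exp(O(Q))$ different chains
$Y_1\subseteq\dots\subseteq Y_J$.

Fix a chain. Call a level $\nu$ \emph{balanced} if each of its blocks contains
at least $|Y_\nu|/8$ elements of $Y_\nu$. A given block contains each prime
independently with probability at least $\frac14$. By Hoeffding's inequality,
level $\nu$ is unbalanced with probability at most $3\exp(-|Y_\nu|/32)$. Levels
of the same parity are independent. So all members of a given set $\mathcal L$
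of levels of one parity are unbalanced with probability at most
\[
 3^J\exp\Bigl(-\frac1{32}\sum_{\nu\in\mathcal L}|Y_\nu|\Bigr).
\]
There are $\exp(O(Q))$ choices of the chain and of $\mathcal L$. By the union
bound we can fix the schedule so that, for every $d$,
\begin{equation}\label{eq:unbalanced}
 \sum_{\nu\text{ unbalanced}}|Y_\nu|\ll Q.
\end{equation}

Call $\nu$ \emph{good} if $1<\nu<J$, the levels $\nu-1,\nu,\nu+1$ are balanced,
and $|Y_{\nu-1}|\ge|Y_\nu|/2$. If $G_i$ belongs to a good level $\nu$, then
\[
 |Z_{i\pm1}(d)|\ge|Y_\nu|/16\ge|Z_i(d)|/16,
\]
so $i$ is regular. The sets $Z_i(d)$ of level $\nu$ partition $Y_\nu$. It
therefore suffices to bound the sum of $|Y_\nu|$ over the levels that are not
good.

The levels $1$ and $J$ contribute at most $2|\PP|$. If
$|Y_{\nu-1}|<|Y_\nu|/2$, then $|Y_\nu|\le2(|Y_\nu|-|Y_{\nu-1}|)$, so these levels
also contribute at most $2|\PP|$. For every remaining level $\nu$ that is not
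good there is an unbalanced $\nu'\in\{\nu-1,\nu,\nu+1\}$, and
$|Y_\nu|\le2|Y_{\nu'}|$. Each $\nu'$ serves at most three levels. By
(\ref{eq:unbalanced}) the total is $O(Q)$.
\end{proof}

\end{document}
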